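\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\title{A quasi-polynomial bound for hypergraph designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an $r$-uniform hypergraph $F$, an $F$-design of order $n$ is a partition
of the edges of the complete $r$-uniform hypergraph on $n$ vertices into copies
of $F$. Glock, K\"uhn, Lo and Osthus showed that the obvious divisibility
conditions guarantee an $F$-design once $n$ reaches some threshold $n_0(F)$.
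We prove that $n_0(F)\le\exp((\log k)^{C})$ for every $F$ on $k$ vertices,
where $C$ depends only on $r$. The main step is an algebraic decomposition of a
complete multipartite hypergraph of quasi-polynomial order into copies of an
arbitrary $F$, which takes the place of the R\"odl nibble.
\end{abstract}

\section{Introduction}\label{s:intro}

An \emph{$r$-graph} is a hypergraph whose edges all have size $r$, and $K_n^r$
is the complete $r$-graph on $n$ vertices. Let $F$ be an $r$-graph with at least
one edge. An \emph{$F$-decomposition} of an $r$-graph $G$ is a set of copies of
$F$ that partition the edges of $G$. An $F$-decomposition of $K_n^r$ is an
\emph{$F$-design} of order $n$. When $F=K_k^r$, this is a Steiner system
$S(r,k,n)$.

The \emph{degree} of a set of vertices is the number of edges containing it. Let
$d_j(F)$ be the greatest common divisor of the degrees of the $j$-sets in $F$.
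We call $G$ \emph{$F$-divisible} if, for $0\le j<r$, the degree of every $j$-set
in $G$ is a multiple of $d_j(F)$. This condition is necessary for an
$F$-decomposition. That it is sufficient for $G=K_n^r$ and large $n$ was proved
by Wilson \cite{Wil76} for graphs, by Keevash \cite{Kee14} for complete $F$, and
by Glock, K\"uhn, Lo and Osthus \cite{GKLO} for all $F$ (see also \cite{Kee18}).
These theorems leave open the problem of how large $n$ has to be in terms of
$F$. We show that quasi-polynomial order is always enough.

\begin{theorem}\label{t:main}
For every $r$ there is a constant $C$ with the following property. Let $k\ge3$
and let $F$ be an $r$-graph with at most $k$ vertices and at least one edge. If
\[
n\ge\exp\bigl((\log k)^{C}\bigr)
\]
and $K_n^r$ is $F$-divisible, then there is an $F$-design of order $n$.
\end{theorem}

We know of no published bound for general $F$ that is subexponential in $k$.
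For complete $F$, Keevash \cite{Kee24} gives an explicit threshold whose
logarithm is polynomial in $k$ when $r$ is fixed, and asks whether this
logarithm can be taken to be $O(\binom kr)$ with an absolute implied constant.
Theorem~\ref{t:main} gives much more when $r$ is fixed and $k$ is large. We do
not track the dependence on $r$, so we do not answer that question in full. At
the other extreme, Cui, Feng, Liu, Xu, Yu and Zhao \cite{Cui26} recently
constructed systems $S(r,r+1,n)$ with $n$ exponential in $r$. We do not know
whether the bound in Theorem~\ref{t:main} can be made polynomial for every $F$.

The proofs in \cite{DP24,GKLO,Kee14,Kee18,Kee24} cover most of the edges by the
semi-random method of R\"odl \cite{Rod85}, which keeps the uncovered edges
random-like. That method is not available in our range, because a random
$r$-graph of density $1/2$ is unlikely to contain even one $K_k^r$ unless
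$\log n$ has order $k^{r-1}$. We use the following theorem instead. A set is
\emph{transversal} if it has at most one vertex in each part of a given
partition, and $K_q^r(N)$ is the $r$-graph of all transversal $r$-sets on $q$
parts of size $N$.

\begin{theorem}\label{t:multi}
For every $r$ there is a constant $C$ with the following property. Let $k\ge3$
and let $q$ be a power of $2$ with $\max\{2,r\}\le q\le k$. Let $F$ be an
$r$-graph with at most $k$ vertices and at least one edge, whose vertices are
divided into $q$ possibly empty parts so that every edge is transversal. Then
for some $N\le\exp((\log k)^{C})$ there is an $F$-decomposition of $K_q^r(N)$
in which the parts of each copy lie inside distinct parts of $K_q^r(N)$.
\end{theorem}

To prove Theorem~\ref{t:multi} we first treat the case of $r$ parts. We then
sort the $r$-sets of parts into $(\log k)^{O(1)}$ classes, and use polynomials
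over finite fields to superimpose one solution for each class, in such a way
that every edge is affected only by the solution for its own class.

Several ingredients have earlier sources. Lemma~\ref{l:dense} uses sets with
small intersections in the manner of Nisan and Wigderson \cite{NW94}. Moving
holes in a product of boxes is a device of Gruslys, Leader and Tan \cite{GLT16}.
Removing multiplicities by linear algebra goes back to Wilson \cite{Wil74} and
Blanchard \cite{Bla95}, and Lemma~\ref{l:select} resembles the key distribution
scheme of Blom \cite{Blo85}. In deducing Theorem~\ref{t:main} we adapt the local
decoders and the splitting and elimination steps of Keevash \cite{Kee24} (see
also \cite{DKP24}), the short differences used in \cite{Cui26}, and the
well-separated decompositions and cover down procedure of \cite{GKLO}.

Section~\ref{s:prelim} collects notation and known results.
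Section~\ref{s:box} deals with $r$-partite hypergraphs, and
Theorem~\ref{t:multi} is proved in Section~\ref{s:multi}.
Sections~\ref{s:signed} and~\ref{s:robust} show that multipartite hypergraphs
can still be decomposed after a sparse set of edges is removed. We prove
Theorem~\ref{t:main} in Section~\ref{s:complete}.

\section{Preliminaries}\label{s:prelim}

We write $[m]=\{1,\dots,m\}$ and identify an $r$-graph with its edge set.
Implied constants depend only on $r$ (and on $R$ in Section~\ref{s:robust}).
Since $F$ is allowed to have fewer than $k$ vertices, and $C$ may be increased,
we assume throughout that $k$ is sufficiently large. A quantity is
\emph{moderate} if it is at most $\exp((\log k)^{O(1)})$. A product of
$(\log k)^{O(1)}$ moderate quantities is moderate. If $h$ is moderate, then so
is $\exp((\log h)^{O(1)})$.

The vertex set of a copy of an $r$-graph includes its isolated vertices. A
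collection of copies is \emph{separated} if any two share at most $r$ vertices.
The \emph{blow-up} $A(m)$ of an $r$-graph $A$ is obtained by replacing each
vertex with a class of $m$ vertices, and each edge with all $m^r$ transversals
of its classes. A \emph{lift} of $A$ is a copy obtained by choosing one vertex
from each class. An integer is \emph{$h$-rich} if every prime power in its
factorisation is at least $h$. Part (a) below is the classical polynomial
construction of orthogonal arrays \cite{Bus52}.

\begin{lemma}\label{l:blow}
Let $A$ be an $r$-graph with at most $h$ vertices and at least one edge.
\begin{itemize}
\item[(a)] If $m$ is $h$-rich, then $A(m)$ decomposes into lifts of $A$, any two
of which share fewer than $r$ vertices. Any one lift may be prescribed.
\item[(b)] If $Q_0,\dots,Q_{t-1}$ are non-empty subgraphs of $A$ and
$p\ge\max\{h,t\}$ is prime, then each $Q_c(p)\subseteq A(p)$ can be decomposed
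into lifts of $Q_c$ so that all these lifts together are separated.
\end{itemize}
\end{lemma}

\begin{proof}
If $m$ is a prime power, label the vertices of $A$ by distinct elements of
$\F_m$ and take the graphs of all polynomials of degree less than $r$. Taking
products and relabelling the classes gives (a). For (b), lift $Q_c$ using the
polynomials $cX^r+f$ with $\deg f<r$.
\end{proof}

We need two results from design theory.

\begin{theorem}[\cite{KLP17}]\label{t:klp}
For $q\ge r$ there is a non-empty set of $q^{O(1)}$ permutations of $[q]$ such
that a uniformly random member maps any given $r$-tuple of distinct elements to
a uniformly random such tuple.
\end{theorem}

We write integer combinations of $j$-sets as square-free polynomials of degree
$j$, with one variable for each vertex. Such a polynomial is \emph{null} if it is
annihilated by the sum of all partial derivatives. Equivalently, every set of
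size less than $j$ has degree zero, where degrees are counted with coefficients.

\begin{theorem}[\cite{GLL80,GJ73}]\label{t:null}
Every null polynomial of degree $j$ on a given set of variables is an integer
combination of products $(a_1-b_1)\cdots(a_j-b_j)$ in $2j$ distinct variables
from that set.
\end{theorem}

We also use the bounded differences inequality (see \cite{McD89}) in the
following form. Suppose $X$ is a function of independent uniformly random
permutations, where the $i$th permutes $m_i$ objects and applying a
transposition to it changes $X$ by at most $c_i$. Then
\begin{equation}\label{e:azuma}
\Pr(X\ge \mathbb{E}X+a)\le\exp\Bigl(-a^2\big/\bigl(2\textstyle\sum_i m_ic_i^2\bigr)\Bigr).
\end{equation}

\section{Tilings of boxes}\label{s:box}

In this section we decompose complete $r$-partite $r$-graphs. A \emph{box} is a
product $X_1\times\dots\times X_r$ of finite sets, and a \emph{line} is obtained
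by fixing its first $r-1$ coordinates. Let $P$ be a non-empty subset of a box
$U_1\times\dots\times U_r$ with all $|U_i|\le k$. A \emph{tile} is the image of
$P$ under injections $U_i\to X_i$, and a disjoint union of tiles is
\emph{tileable}. We multiply boxes coordinate by coordinate. If $T$ is tileable
and $T'$ is any subset of another box, then $T\times T'$ is tileable.

Put $b=r\lceil\log_2k\rceil$, $\Gamma=\F_2^b$ and $\delta=|P|/|\Gamma|$, and
let $X$ be the space of $b\times b$ matrices over $\F_2$.

\begin{lemma}\label{l:dense}
Let $r\ge2$.
\begin{itemize}
\item[(a)] The box $\Gamma^r$ has a tileable subset with exactly $|P|$ points on
every line.
\item[(b)] The box $X\times\dots\times X\times\Gamma^2$ has a tileable subset
containing the same proportion $\beta\ge1/12$ of every line.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Gamma$ as a direct sum of $r$ spaces, the $i$th containing $U_i$. This
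makes $P$ a subset of $\Gamma$. Let
$P^*=\{x\in\Gamma^r:x_1+\dots+x_r\in P\}$. The tiles given by the maps
$u\mapsto u+a_i$, where $a_1+\dots+a_r=0$, partition $P^*$. This proves (a).

For (b), let $m=\lceil1/(6\delta)\rceil\le|\Gamma|$. Choose functions
$\phi_1,\dots,\phi_m:[b]\to[b]$, and let $\alpha(j,j')$ be the number of places
where $\phi_j$ and $\phi_{j'}$ agree. For a random $\phi_j$ the mean of
$2^{\alpha(j,j')}$ is $(1+1/b)^b<3$. Choosing the functions in turn, we can
therefore ensure that
\begin{equation}\label{e:nw}
\delta\sum_{j'<j}2^{\alpha(j,j')}\le3\delta(m-1)\le\frac12
\qquad\text{for all }j.
\end{equation}
Define $\ell_j:X\to\Gamma$ by $\ell_j(x)=(x_{i,\phi_j(i)})_{i\in[b]}$, and let
$X^{(j)}$ be the subspace supported on these $b$ positions. Regard $\Gamma$ as a
field, take distinct $\lambda_1,\dots,\lambda_m\in\Gamma$, and for
$y=(a,a')\in\Gamma^2$ put $y_j=a+\lambda_ja'$. For uniform $y$, the values $y_j$
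are uniform and pairwise independent.

Fix $j$ and cosets $B_1,\dots,B_{r-1}$ of $X^{(j)}$. Call $y$ \emph{blocked} if
$\ell_{j'}(x_1+\dots+x_{r-1})+y_{j'}\in P$ for some $j'<j$ and some
$x_i\in B_i$. Here the first summand takes only $2^{\alpha(j,j')}$ values. By
\eqref{e:nw}, at most half of the $y$ with any given value of $y_j$ are blocked.
Hence there are $|\Gamma|/2$ disjoint sets $B_r$ of unblocked elements, each
mapped bijectively to $\Gamma$ by $y\mapsto y_j$. For each of them, take the
points of $B_1\times\dots\times B_r$ that satisfy
\[
\ell_j(x_1+\dots+x_{r-1})+y_j\in P.
\]
These form a copy of $P^*$. Doing this for all choices of cosets gives a
tileable set $T_j$ containing a proportion $\delta/2$ of every line. It is
disjoint from $T_{j'}$ for $j'<j$, because only unblocked $y$ were used. The
union of the $T_j$ has $\beta=m\delta/2\ge1/12$.
\end{proof}

\begin{theorem}\label{t:box}
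There is an $N\ge2$ with $\log N=O((\log k)^{2r-1})$ such that every box whose
side lengths are multiples of $N$ is tileable.
\end{theorem}

\begin{proof}
It suffices to find one tileable box of this size. We use induction on $r$. For
$r=1$, take $k|P|$ points.

Let $r\ge2$, and choose $u\in U_r$ that occurs in some point of $P$. By
induction, an $(r-1)$-dimensional box $A$ with $\log|A|=O((\log k)^{2r-3})$ is
tiled by copies of $\{p:(p,u)\in P\}$. Extend each to a copy of $P$ by sending
$u$ to a common element $0$ and the rest of $U_r$ to new elements used by no
other copy. This gives a tileable set $M\subseteq A\times\Lambda$ that contains
$A\times\{0\}$, where $|\Lambda|\le k|A|$. We call $0$ the \emph{apex} of $M$.

Let $T$ be the set in Lemma~\ref{l:dense}(b), and let $t$ be least with
$(11/12)^t\le\delta/|\Lambda|$. In the product of $t$ copies of the box of that
lemma, the points having some factor in $T$ form a tileable set, as we see by
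sorting them by the first such factor. Multiply the last side by $|P|$. We
obtain a box $Z\times Y$, where $Z$ has dimension $r-1$, and a subset $E$ with
tileable complement. Each line contains exactly $h$ points of $E$, where $|P|$
divides $h$ and $h|\Lambda|\le\delta|Y|$.

For $a\in A$, let $\nu(a)$ be the number of $\lambda\in\Lambda$ with
$(a,\lambda)\notin M$. The set $Y$ contains $\nu(a)h/|P|$ disjoint subsets of
size $|\Gamma|$, and the sides of $Z$ are multiples of $|\Gamma|$. So
Lemma~\ref{l:dense}(a) gives a tileable set $D_a\subseteq Z\times Y$ with exactly
$\nu(a)h$ points on each line.

We tile the box of points $(a_1,a_2,z;j,\lambda,y)$, where
$(a_1,a_2,z)\in A\times A\times Z$ gives the first $r-1$ coordinates and
$(j,\lambda,y)\in\{1,2\}\times\Lambda\times Y$ is the last. For each $j$, the
points with $(a_j,\lambda)\in M$ form copies of $M$ indexed by $(a_{3-j},z,y)$.
The points with $(a_j,\lambda)\notin M$ and $(z,y)\notin E$ form a tileable set.
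The remaining points fall into \emph{holes}, in each of which $a_{3-j}$ ranges
over $A$ and everything else is fixed.

Given $j$, $a_j$ and $z$, there are $\nu(a_j)h$ holes. Match them with the
elements $y'$ such that $(z,y')\in D_{a_j}$. For a hole matched with $y'$, take
the copy of $M$ in the other half of the box that is indexed by $(a_j,z,y')$,
and replace its apex $(3-j,0,y')$ by the last coordinate of the hole. This
covers the hole, and no copy of $M$ is changed twice. The points now uncovered
are those of the form $(a_1,a_2,z;3-j,0,y')$ with $(z,y')\in D_{a_j}$. For fixed
$j$, $a_1$ and $a_2$ they form a copy of $D_{a_j}$, so they can be tiled too.

Finally, the logarithm of the size of the box is
$O(\log|A|+tb^2)=O((\log k)^{2r-1})$.
\end{proof}

\section{Complete multipartite hypergraphs}\label{s:multi}

This section contains the proof of Theorem~\ref{t:multi}. Let $q=2^d$ and index
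the parts by $Z=\{0,1\}^d$. For $z\in Z$, let $z_{<l}$ be the string of its first
$l-1$ digits. In any field of order at least $q$, we identify the strings of
each length with distinct field elements.

The \emph{pattern} of an $r$-tuple of distinct strings records, for each pair of
entries, the first digit at which they differ. A \emph{shape} is the pattern of
a lexicographically increasing tuple. A shape is determined by its values on
consecutive entries, so there are at most $d^{r-1}$ shapes. Given a tuple with
pattern $\tau$, let $a_\tau$ be the sum over $l\in[d]$ of the number of distinct
prefixes of length $l-1$ among its entries. This depends only on $\tau$.
Choosing digits one position at a time shows that exactly $2^{a_\tau}$ tuples
have pattern $\tau$.

Let $i<j$. In an increasing tuple of shape $\tau$, entry $i$ has a $0$ and entry
$j$ has a $1$ at a digit determined by $\tau$, $i$ and $j$. Hence we can fix a
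map $i_\tau:Z\to[r]$ such that $i_\tau(\zeta_i)=i$ for every increasing tuple
$\zeta$ of shape $\tau$.

\begin{lemma}\label{l:select}
Let $\tau$ be a shape and $\K$ a field of order at least $q$. There are
$\K$-spaces $C$ and $W\supseteq\K$ of dimension $O(1)$, and linear maps
$h_z:C\to W$ for $z\in Z$, with the following property. For an increasing tuple
$\zeta$, the map $(h_{\zeta_1},\dots,h_{\zeta_r}):C\to W^r$ is surjective unless
$\zeta$ has shape $\tau$. If $\zeta$ has shape $\tau$, then its image is the
kernel of a linear functional that restricts to the sum on $\K^r$.
\end{lemma}

\begin{proof}
For suitable $l_1,\dots,l_{r-1}$, a tuple $(z_1,\dots,z_r)$ is increasing of shape
$\tau$ exactly when, for each $i<r$, the strings $z_i$ and $z_{i+1}$ agree before
digit $l_i$ and have $0$ and $1$ there respectively. These conditions can be
written as $\sum_i\alpha_i(z_i)=0$ for functions $\alpha_i:Z\to\K^{3(r-1)}$.

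Let $C$ consist of all $(f_1,\dots,f_r,v)$, where $v\in\K^{3(r-1)}$ and the $f_i$
are polynomials in $X_1,\dots,X_r$, of degree less than $r$ in each variable,
with $\sum_if_i=0$. For $i=i_\tau(z)$, put
\[
h_z(f_1,\dots,f_r,v)=f_i\big|_{X_i=z}+v\cdot\alpha_i(z).
\]
This lies in the space $W$ of polynomials in $r-1$ variables of degree less than
$r$ in each.

If $i_\tau$ misses a value on the entries of $\zeta$, then the polynomials $f_i$
that occur are unconstrained, and surjectivity follows by interpolation.
Otherwise, list the entries as $z_1,\dots,z_r$ with $i_\tau(z_i)=i$. Regard
$w_i\in W$ as a polynomial in the variables other than $X_i$, and let
$\psi(w)=\sum_iw_i(z_1,\dots,z_r)$. The value of $\psi$ on the image of
$(f_1,\dots,f_r,v)$ is $v\cdot\sum_i\alpha_i(z_i)$. If $\psi(w)=0$, then
$\sum_iw_i=\sum_i(X_i-z_i)g_i$ with every summand of degree less than $r$ in each
variable. Taking $f_i=w_i-(X_i-z_i)g_i$ and $v=0$ shows that $w$ is in the image.
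So the image is $\ker\psi$ if $\sum_i\alpha_i(z_i)=0$, and is $W^r$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:multi}]
Take vertex-disjoint copies of $F$, one for each permutation in
Theorem~\ref{t:klp}, and use that permutation to assign the parts of the copy to
elements of $Z$. Call the union $G$, and let $t(u)\in Z$ be the \emph{type}
assigned to a vertex $u$. Then $G$ has $k^{O(1)}$ vertices, and every $r$-set of
types carries the same number $\mu$ of edges. It suffices to decompose some
$K_q^r(N)$ into copies of $G$ that send different types into different parts,
and each type into a single part.

\emph{Moving the types.} Let $\F$ be the field of order $2^m$, where $m=2rd+1$,
and write its additive group as $\F_2\times Y$. Let $\Pi$ be the space of tuples
$g=(g_1,\dots,g_d)$ of polynomials over $\F$ of degree less than $r$. For
$t\in Z$, write $g_l(t_{<l})=(b_l,y_l)$ and put
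\[
g(t)=t+(b_1,\dots,b_d)\in Z,\qquad y(g,t)=(y_1,\dots,y_d)\in Y^d .
\]
The map $t\mapsto g(t)$ is a permutation of $Z$ that preserves patterns.

For a shape $\tau$, let $P_\tau\subseteq(V(G)\times Y^d)^r$ consist of the tuples
$((u_i,y^i))_{i\in[r]}$ such that $\{u_1,\dots,u_r\}$ is an edge of $G$, the tuple
$(t(u_i))_i$ has pattern $\tau$, and $y^i_l=y^j_l$ whenever
$t(u_i)_{<l}=t(u_j)_{<l}$. Then
$|P_\tau|=\mu2^{a_\tau}|Y|^{a_\tau}=\mu|\F|^{a_\tau}$.

\emph{One tiling for each shape.} Theorem~\ref{t:box} gives a moderate $N_\tau$
for $P_\tau$. Let $A=\prod_\tau N_\tau^{rm}$, and let $\K_1,\dots,\K_J$ be the
fields whose orders are the prime powers in the factorisation of $A$. All of
them, like $\F$, have more than $q^{2r}$ elements. Put
\[
\Gamma_\tau=\F^{a_\tau}\times\K_1\times\dots\times\K_J .
\]
This is a direct sum of groups of prime order, so it is a direct sum of $r$
subgroups whose orders are multiples of $N_\tau$. The box formed by these
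subgroups is tiled by $|\Gamma_\tau|/|P_\tau|=A/\mu$ copies of $P_\tau$. Thus we
have injections $x_{\tau,i}(c;\cdot):V(G)\times Y^d\to\Gamma_\tau$, for
$c\in[A/\mu]$ and $i\in[r]$, such that
\begin{equation}\label{e:tile}
[A/\mu]\times P_\tau\to\Gamma_\tau,\qquad
\bigl(c,((u_i,y^i))_i\bigr)\mapsto\sum_ix_{\tau,i}(c;u_i,y^i)
\end{equation}
is a bijection.

\emph{Superimposing the tilings.} Apply Lemma~\ref{l:select} to every $\tau$ and
to each of the $a_\tau+J$ field factors of $\Gamma_\tau$, and take direct sums.
We obtain maps $h_z:C\to\cW=\bigoplus_\tau\cW_\tau$, where
$\Gamma_\tau\subseteq\cW_\tau$. For an increasing tuple $\zeta$ of shape $\tau$,
the image of $(h_{\zeta_i})_i$ is the kernel of an additive map
$\psi_\zeta:\cW^r\to\Gamma_\tau$. This map depends only on the
$\cW_\tau$-components, and restricts to the sum on $\Gamma_\tau^r$.

Let $\Omega=\Pi\oplus C$, write $g$ for the $\Pi$-component of
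$\omega\in\Omega$, and regard $h_z$ as a map on $\Omega$. Both $\Omega$ and $\cW$
are direct sums of one vector space over each of $\F,\K_1,\dots,\K_J$. Given an
increasing tuple $\zeta$ and a tuple $(t_1,\dots,t_r)$, both with pattern $\tau$,
consider the map
\begin{equation}\label{e:known}
\omega\mapsto\Bigl(\bigl(g_l((t_i)_{<l})\bigr)_{i,l},\ \bigl(h_{\zeta_i}(\omega)\bigr)_i\Bigr).
\end{equation}
On the summand over $\F$ its rank is $a_\tau+(r\dim\cW-a_\tau)$, and on each
other summand it is $r\dim\cW-1$, where $\dim\cW$ refers to the corresponding
summand of $\cW$. So in each summand the dimension of the kernel does not depend
on $\zeta$ or on the $t_i$. By adding fewer than $r$ unused coordinates to each
summand of $\Omega$, we make these dimensions multiples of $r$.

In a summand where the kernel has dimension $r\kappa$, choose for each $z\in Z$
a linear map $m_z$ to a space of dimension $\kappa$. We require
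$(m_{\zeta_i})_i$ to be bijective on the kernel of \eqref{e:known} for all $\zeta$
and $(t_i)_i$. This asks that at most $q^{2r}$ determinants be non-zero. Each is a
non-zero polynomial of degree at most one in every entry of the $m_z$, and the
field has more than $q^{2r}$ elements, so the choice is possible. Combining the
summands gives maps $m_z:\Omega\to\cW'$.

Let the host have vertex set $Z\times\cW\times\cW'$, with parts indexed by $Z$.
Then $N=|\cW||\cW'|$ is moderate. For $c\in[A/\mu]$ and $\omega\in\Omega$, send
$u\in V(G)$ to
\[
\Bigl(z,\ h_z(\omega)+\sum_\tau x_{\tau,i_\tau(z)}(c;u,y),\ m_z(\omega)\Bigr),
\qquad\text{where } z=g(t(u)),\ y=y(g,t(u)).
\]
Vertices of different types go to different parts. Vertices of the same type go
to the same part and have different second coordinates. So this defines a copy
of $G$ of the required kind.

Now take an edge $\{(\zeta_i,w_i,w_i'):i\in[r]\}$ of the host, with $\zeta$
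increasing of shape $\tau$. Suppose it is the image of an edge $(u_1,\dots,u_r)$
in the copy indexed by $(c,\omega)$, and let $y^i=y(g,t(u_i))$. Then
$((u_i,y^i))_i\in P_\tau$ and
\[
\psi_\zeta(w_1,\dots,w_r)=\sum_ix_{\tau,i}(c;u_i,y^i).
\]
By \eqref{e:tile}, this equation has exactly one solution for $c$, the $u_i$ and
the $y^i$. Given that solution, the conditions $g(t(u_i))=\zeta_i$ and
$y(g,t(u_i))=y^i$ prescribe the values $g_l(t(u_i)_{<l})$. They do so
consistently, because the patterns agree and by the definition of $P_\tau$. The
$w_i$ prescribe a value of $(h_{\zeta_i}(\omega))_i$ in $\ker\psi_\zeta$. These
conditions together define a coset of the kernel of \eqref{e:known}, and exactly
one $\omega$ in that coset has $m_{\zeta_i}(\omega)=w_i'$ for all $i$. Hence every
edge is covered exactly once.
\end{proof}

\section{Signed decompositions}\label{s:signed}

In this section and the next, $\cF$ is a non-empty family of $k^{O(1)}$ $r$-graphs,
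each with exactly $k$ vertices and at least one edge. A \emph{copy} means a copy of
a member of $\cF$. Let $d_j$ be the greatest common divisor of the $d_j(F)$ for
$F\in\cF$, and define \emph{divisible} using these numbers. For a multiset $\Phi$
of signed copies, $\partial\Phi$ is the signed sum of their edge sets.

Let $V$ be a union of $s$ parts of size $N$, and let $n=sN$. A family of sets is
\emph{$\theta$-sparse} if every set can be extended to a member by adding one
vertex in at most $\theta n$ ways. A multiset of sets is \emph{$\theta$-bounded}
if every $W\subseteq V$ with $|W|<r$ lies in at most $\theta n^{r-|W|}$ members.
Its \emph{multiplicity} is the largest number of members containing an
$r$-subset of $V$. We apply these terms, and the term transversal, to copies
through their vertex sets, ignoring signs.

We will build configurations using a set $U$ of extra vertices, and then place
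those vertices in $V$ at random.

\begin{lemma}\label{l:random}
Let $2\le h\le n$, and let $\cY$ be a $\theta$-bounded multiset of subsets of
$V\cup U$. Suppose each member has between $r$ and $h$ elements, and each
$u\in U$ lies in at most $h$ members. Call an $r$-subset of a member \emph{new}
if it meets $U$. Give the elements of $U$ images in $V$ one at a time, possibly
stopping early, where each image is uniform in a set of at least $n/2$ vertices
determined by the earlier choices. Then, for any family $\cT$ of $r$-subsets of
$V$, with probability at least $1-n^{-2r-2}$ at most
$h^{O(1)}(\theta|\cT|+\log n)$ new sets are mapped onto members of $\cT$.
\end{lemma}

\begin{proof}
For a new set $T$, let $p_T$ be $r!(2/n)^{|T\cap U|}$ times the number of members
of $\cT$ that contain $T\cap V$. By boundedness,
$\mu=\sum_Tp_T=O(h^r\theta|\cT|)$. Colour the new sets with $h^{O(1)}$ colours
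so that sets of the same colour share no element of $U$. Any given sets of one
colour all land in $\cT$ with probability at most the product of their $p_T$. So
the probability that $a$ sets of a given colour land in $\cT$ is at most
$\mu^a/a!$, which is at most $2^{-a}$ when $a\ge6\mu$. Take
$a=6\mu+O(\log n)$ and sum over the colours.
\end{proof}

Suppose also that $s\ge2h^2$, that $\log n\le k\le h$, and that each member meets
$V$ in a transversal set. Place each $u$ outside the parts already met by the
members containing it. Apply the lemma, for each $W$ with $|W|\le r$, to the
family of $r$-sets containing $W$. This gives a placement in which all members
are transversal, the multiset is $h^{O(1)}(\theta+1/n)$-bounded, and the
multiplicity grows by at most $h^{O(1)}(\theta+1)$. We call it a \emph{plain
placement}.

A \emph{$j$-octahedron} is a product $(a_1-b_1)\cdots(a_j-b_j)$ in $2j$ distinct
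vertices such that no part meets two different factors. Its monomials are its
\emph{faces}, and they are transversal. Order the parts, and the vertices in
each part. An octahedron is \emph{local} if each factor joins either consecutive
vertices of a part, or the first vertices of two parts whose positions differ by
less than $3r$. Each $j$-set is a face of $O(1)$ local octahedra.

\begin{lemma}\label{l:oct}
\begin{itemize}
\item[(a)] Let $j\le r$. A null polynomial supported on transversal $j$-sets is an
integer combination of local octahedra. If it avoids a given set of at most $r$
parts, then the octahedra may be chosen to avoid them too.
\item[(b)] Let $M\ge2$ divide $N$, and let $L$ be a $\theta$-sparse set of
transversal $r$-sets. There is a set of $r$-octahedra whose integer span contains
every null polynomial supported on $L$, and whose multiset of faces is
$O(M^r\theta+1/M)$-bounded with multiplicity $O(1)$.
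\end{itemize}
\end{lemma}

\begin{proof}
For (a), change basis in each part to the first vertex and the consecutive
differences. The polynomial becomes $\sum_J\pi_Jz_J$, where the $\pi_J$ are
distinct products of differences and $z_J$ involves only first vertices of the
other parts. The sum of the partial derivatives annihilates differences, so each
$z_J$ is null, and Theorem~\ref{t:null} applies to it. Suppose a resulting factor
$a-b$ passes over a permitted part not used by its octahedron. If $c$ is the
first vertex of that part, write $a-b=(a-c)+(c-b)$. When no such step remains,
all the octahedra are local.

For (b), write each part as $[N/M]\times\{0,\dots,M-1\}$. Fixing the first
coordinate in one part gives a \emph{strand}. Fixing the second coordinate in
all parts gives a \emph{layer}. Call $(x,a+1)-(x,a)$ a \emph{fine difference} of
index $a$. We use two kinds of octahedra. The first kind are the products of $r$
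fine differences on the strands of an edge of $L$. The second kind are the
products of $j<r$ fine differences, whose indices sum to $\sigma$ modulo $M$,
with a local $(r-j)$-octahedron of layer $\sigma$.

Let $z$ be null, with each of its monomials on the strands of an edge of $L$. As
before, write $z=\sum_J\pi_Jz_J$, where $\pi_J$ is a product of fine differences
and $z_J$ is a null polynomial on layer $0$. Choose a term with the fewest
differences, let $\sigma$ be its index sum, and let $z_J'$ be $z_J$ moved to layer
$\sigma$. By (a), $\pi_Jz_J'$ is in the span of our octahedra. Subtracting it
removes the chosen term, changes only terms with more differences, and preserves
the condition on strands. Repeating this reduces $z$ to zero.

Each vertex occurs in $O(1)$ possible factors, which bounds the multiplicity. An
$(r-1)$-set extends to a face of the first kind in at most $M^r\theta n$ ways. It
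extends to a face of the second kind in $O(n/M)$ ways, because it determines the
layer of the missing vertex up to $O(1)$ possibilities.
\end{proof}

Let $O$ be a $j$-octahedron and let $S$ be a $j$-set of vertices of some
$F\in\cF$. For each face of $O$, take a copy of $F$, with the sign of that face,
that sends the $i$th vertex of $S$ to the vertex chosen from the $i$th factor. Send
$V(F)\setminus S$ to the same extra vertices in all $2^j$ copies. We call this a
\emph{switch}. The edges of $F$ that do not contain $S$ cancel. Hence in the
signed sum all sets of size less than $j$ have degree zero, and the degrees of
the $j$-sets are given by $\deg_F(S)\,O$. If $S$ is an edge, the sum is $O$
itself.

\begin{lemma}\label{l:decode}
There is a positive integer $w=k^{O(1)}$ such that, for any $r$-set $e$, we have
$we=\partial\Psi$ for a multiset $\Psi$ of $k^{O(1)}$ signed copies on $e$ and $k$
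extra vertices.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:klp}, some multiple of $K_k^r$ is a sum of $k^{O(1)}$ copies. On
$k+r$ points, the inclusion matrix of $r$-sets and $k$-sets is invertible
\cite{Got66}. So $e$ is a unique rational combination of the $\binom{k+r}{r}$
cliques $K_k^r$. By symmetry, the coefficient of a clique depends only on the size
of its intersection with $e$. These $r+1$ coefficients are the unique solution of
a linear system with integer entries at most $(k+r)^r$. Now apply Cramer's rule.
\end{proof}

We call $\Psi$ a \emph{decoder}.

\begin{lemma}\label{l:integral}
There is a moderate $K_1$ with the following property. Suppose that $M\ge2$
divides $N$, that $s\ge K_1M^{r+1}$ and that $\log n\le k$. Let $L$ be a
divisible $M^{-r-1}$-sparse set of transversal $r$-sets. Then $L=\partial\Phi$
for a multiset $\Phi$ of signed transversal copies that is $(K_1/M)$-bounded and
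has multiplicity at most $K_1$.
\end{lemma}

\begin{proof}
For each $j<r$, each local $j$-octahedron and each choice of $F$ and $S$, form a
switch with its own extra vertices. After a plain placement these copies are
$(k^{O(1)}/n)$-bounded. Their edges together with $L$ therefore form a
$2M^{-r-1}$-sparse set $L'$. Apply Lemma~\ref{l:oct}(b) to $L'$, form a switch
summing to each resulting octahedron, and take another plain placement. All the
copies so far form a $(k^{O(1)}/M)$-bounded multiset of multiplicity $k^{O(1)}$.

We claim that $L$ is an integer combination of these copies. Suppose we have
subtracted a combination after which all sets of size less than $j$ have degree
zero, where $j<r$. The degrees of the $j$-sets form a null polynomial, and its
coefficients are multiples of $d_j$. By Lemma~\ref{l:oct}(a), we can cancel it
with switches on $j$-octahedra. After doing this for $j=0,\dots,r-1$ we are left
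with a null polynomial on $L'$, which the last switches cancel.

Reduce the coefficients of this combination modulo $w$, obtaining $\Phi_0$ with
coefficients in $\{0,\dots,w-1\}$. Then $L-\partial\Phi_0=wz$ with $z$ integral.
The coefficient of $e$ in $z$ has absolute value at most the number of our
copies containing $e$, plus one if $e\in L$. Add the corresponding signed
decoders, and take a final plain placement.
\end{proof}

The next lemma removes the overlaps from a signed decomposition.

\begin{lemma}\label{l:simple}
There is a moderate $K_2$ with the following property. Let $\Phi$ be a multiset
of signed copies on any vertex set $V$, and suppose that $\partial\Phi$ is an
$r$-graph $L$. Then there are a set $U$ of extra vertices and disjoint sets
$\cA^+,\cA^-$ of copies on $V\cup U$, with union $\cA$, such that:
\begin{itemize}
\item[(a)] $\partial\cA^+=L+\partial\cA^-$, the members of $\cA^-$ are
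edge-disjoint, and all their edges meet $U$;
\item[(b)] $\cA$ is separated, and each member has at most $r$ vertices in $V$;
\item[(c)] each member of $\cA$ can be assigned to a member of $\Phi$ that contains
its vertices in $V$, with at most $K_2$ assigned to any one member;
\item[(d)] each $u\in U$ lies in at most $K_2$ members of $\cA$, and the vertices
of $V$ in these members all lie in a single member of $\Phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a prime $p$ with $k\le p\le2k$. For a copy $Q$, Lemma~\ref{l:blow}(b) gives
decompositions $\cD_0(Q)$ and $\cD_1(Q)$ of $Q(p)$ whose union is separated. We
identify $Q$ with a member of $\cD_0(Q)$.

We first describe how to eliminate an edge. Let $Q^+$ and $Q^-$ be copies whose
vertex sets meet exactly in a common edge $e$. Let $Q_1\in\cD_1(Q^+)$ and
$Q_2\in\cD_1(Q^-)$ be the copies covering $e$. Apply Theorem~\ref{t:multi} to the
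disjoint union of the two members of $\cF$ involved, with each vertex in its own
part. The automorphism group of $K_q^r(N)$ is transitive on ordered edges. So this
$r$-graph has two decompositions in which one ordered edge plays the roles that
$e$ plays in $Q_1$ and in $Q_2$. By Lemma~\ref{l:blow}(b), we get an $r$-graph
$H_0$ of moderate size with decompositions $\cD\ni Q_1$ and $\cD'\ni Q_2$ whose
union is separated. Glue $H_0$ to $Q^+(p)$ along $Q_1$ and to $Q^-(p)$ along
$Q_2$, with no other identifications. Then
\begin{align*}
Q^+-Q^-={}&\partial(\cD_1(Q^+)\setminus Q_1)+\partial(\cD'\setminus Q_2)
+\partial(\cD_0(Q^-)\setminus Q^-)\\
&-\partial(\cD_0(Q^+)\setminus Q^+)-\partial(\cD\setminus Q_1)
-\partial(\cD_1(Q^-)\setminus Q_2).
\end{align*}
The copies on the right are separated, and each has at most $r$ vertices in
$V(Q^+)\cup V(Q^-)$. The negative ones decompose the three edge-disjoint
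$r$-graphs $Q^+(p)\setminus Q^+$, $H_0\setminus Q_1$ and $Q^-(p)\setminus Q_2$. The
only edges they cover inside $V(Q^+)\cup V(Q^-)$ are the edges of $Q^-$ other
than $e$.

Now replace each member $Q$ of $\Phi$ by $\cD_1(Q)$ with the same sign and
$\cD_0(Q)\setminus Q$ with the opposite sign, using different extra vertices each
time. Every edge that meets $U$ is then in one positive and one negative copy,
and every copy has at most $r$ vertices in $V$. Each edge $e\subseteq V$ is in
at least as many positive copies as negative ones. Pair each negative copy at $e$
with its own positive copy at $e$, and replace the pair by the right hand side
above, again with new extra vertices. No copy is in two pairs. Let $\cA^+$ and
$\cA^-$ be the resulting positive and negative copies. Properties (a) and (b)
follow from the previous paragraph. Properties (c) and (d) hold because every
replacement has moderate size, and the replacement for a pair at $e$ meets $V$
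only in $e$.
\end{proof}

\section{Nearly complete multipartite hypergraphs}\label{s:robust}

We now construct a decomposition that can be altered locally. A
\emph{$\rho$-box} in $K_q^r(N)$ is a copy of $K_r^r(\rho)$ whose sides lie inside
$r$ distinct parts.

\begin{lemma}\label{l:zone}
There are moderate $q$, $N_1$ and $\rho$, with $\rho$ being $k$-rich, such that
$H=K_q^r(N_1\rho)$ has a separated decomposition into transversal copies, and so
does $H$ minus any $\rho$-box.
\end{lemma}

\begin{proof}
Let $\rho_0=(2w)^{\lceil\log_2k\rceil}$. Let $B=K_r^r(\rho_0)$ have sides $B_i$, and
fix $x_i\in B_i$. Then
\[
B=\prod_{i=1}^r\Bigl(\rho_0x_i+\sum_{x\in B_i}(x-x_i)\Bigr)
\]
is congruent modulo $w$ to a sum of octahedra. Using switches and decoders, we
write $B=\partial\Phi$, where $\Phi$ has moderate size and each copy has at most
one vertex in each side. Apply Lemma~\ref{l:simple} and put $A=\partial\cA^+$.
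Then $A$ is an $r$-graph containing $B$, and $\cA^-$ decomposes $A\setminus B$.
Take the sides of $B$ as parts and put every other vertex in its own part. All
members of $\cA$ are then transversal.

By Theorem~\ref{t:multi}, some $K_q^r(N')$ of moderate size decomposes into copies
of $A$ that respect the parts. By Lemma~\ref{l:blow}(a) we may assume that
$\rho_0$ divides $N'$. Thus $K_q^r(N')$ decomposes into transversal copies, both
with and without one $\rho_0$-box. Blow up by a moderate prime $p$ large enough
for Lemma~\ref{l:blow}(b), and put $\rho=\rho_0p$. All $\rho$-boxes are equivalent
under automorphisms of $H$.
\end{proof}

\begin{theorem}\label{t:robust}
Let $R\ge r$. There is a moderate $K$ such that, for every power of two $s\ge K$,
there is an $N^*\le\exp((\log s)^{O(1)})$ with the following property. Let
$N/N^*$ be a $K$-rich integer, let $n=sN$, and suppose that $\log n\le k$. Let $G$
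be obtained from $K_s^r(N)$ by deleting at most $R$ parts and a $K^{-1}$-sparse
set $D$ of edges. Let $\cB$ be a $K^{-1}$-sparse family of transversal sets with
sizes in $\{r+1,\dots,R\}$. If $G$ is divisible, then it has a separated
decomposition, of multiplicity at most $K$, into transversal copies whose vertex
sets avoid the deleted parts and contain no member of $\cB$.
\end{theorem}

\begin{proof}
Let $h$ be a moderate upper bound for $k$, $K_1$, $K_2$ and $|V(H)|$. For a
sufficiently large constant $C$, let $M$ be the least power of two exceeding
$h^C$, and put $\theta=M^{-r-1}/2$ and $K=\lceil(h/\theta)^C\rceil$. By
Theorem~\ref{t:multi}, some $K_s^r(N_2)$ decomposes into copies of $K_q^r(N_1)$
that respect the parts. Let $N^*=M\rho N_2$. By Lemma~\ref{l:blow}(a),
$K_s^r(N/\rho)$ has such a decomposition too. Blow it up by $\rho$. This divides
the vertices into \emph{fibres} of size $\rho$, and decomposes $K_s^r(N)$ into
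copies of $H$, which we call \emph{zones}. Each transversal $r$-set lies in exactly
one zone. A zone is \emph{intact} if it avoids the deleted parts and contains no
member of $D\cup\cB$.

\emph{Choosing the zones.} Move this structure by uniformly random permutations
of the fibres within each part, and of the parts. Fix a transversal $(r-1)$-set
$S$ in $G$. Let $X$ count the vertices $x$ for which $S\cup\{x\}$ is an edge of a
zone that is not intact. Condition on what is mapped to the parts of $S$. In a
zone through $S$, every transversal set of at least $r$ fibres has a fibre outside
those parts. Given the images of at most $R$ other fibres from different parts,
its image is uniform among at least $n/(2\rho)$ fibres. By sparseness, the zone
fails to be intact with probability at most $h^{O(1)}/K\le\theta/2$.

Each fibre outside the parts of $S$ lies in only one zone through $S$. So
transposing two such fibres changes $X$ by at most $2h$, and transposing two parts
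changes it by at most $2hN$. By \eqref{e:azuma},
\[
\Pr(X>\theta n)\le\exp(-\theta^2s/(64h^2))<n^{-r}.
\]
We may therefore fix the zones so that $X\le\theta n$ for all $S$. The edges of $G$
outside the intact zones then form a divisible $\theta$-sparse $r$-graph $L$. Apply
Lemma~\ref{l:integral} on the parts of $G$, followed by Lemma~\ref{l:simple}. The
resulting $\cA$ is $(h^{O(1)}/M)$-bounded, with multiplicity $h^{O(1)}$.

\emph{Placing $\cA$.} For $u\in U$, let $\mathcal N(u)$ be the union of the vertex
sets of the members of $\cA$ that contain $u$. By Lemma~\ref{l:simple}(d),
$\mathcal N(u)\cap V$ is transversal. Place the vertices of $U$ one at a time. A
subset of a member of $\cA$ is \emph{completed} when the last of its vertices from
$U$ is placed. Choose each image uniformly from the vertices of $G$ that preserve
the following rules, and stop if there are fewer than $n/2$ of these.
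\begin{itemize}
\item[(i)] For every $u$, the vertices of $\mathcal N(u)$ that are in $V$ or have
been placed lie in distinct parts.
\item[(ii)] The completed $r$-sets lie in distinct intact zones.
\item[(iii)] No completed $(r+1)$-set lies in a zone, and no two meet the same
fibres.
\item[(iv)] No completed set meets the same fibres as a member of $\cB$.
\end{itemize}
Apply Lemma~\ref{l:random} to each single $r$-set and, for each transversal
$(r-1)$-set $S$, to the at most $nh^r$ edges of the zones through $S$. With
positive probability, throughout the process every $r$-set lies in $h^{O(1)}$
members of $\cA$, and at most $h^{O(1)}n/M$ zones through any $S$ have been used
in (ii). Suppose that this happens.

Consider one step. Rule (i) excludes $h^{O(1)}$ parts, and $h^{O(1)}$ sets of size
at most $R+1$ are completed. For each of them, the zones that are not intact or
already used exclude at most $\theta n+h^{O(1)}n/M$ vertices. Rule (iii) excludes
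$h^{O(1)}$ vertices, and rule (iv) excludes $h^{O(1)}n/K$. If two $r$-sets completed
at this step are to lie in the same zone, then their other vertices include a
transversal $r$-set, by (i). This determines the zone, and so excludes at most $h$
vertices. The total is less than $n/2$ when $C$ is large, so the process does not
stop early.

\emph{The decomposition.} For $Q\in\cA^-$, the fibres of its vertices carry a
blow-up $Q(\rho)$. Each edge of $Q$ gives a $\rho$-box in an intact zone, and all
these zones are distinct. Take the following copies:
\begin{itemize}
\item the members of $\cA^+$;
\item for each $Q\in\cA^-$, the lifts other than $Q$ in a decomposition of $Q(\rho)$
containing $Q$, given by Lemma~\ref{l:blow}(a);
\item for each intact zone, the decomposition given by Lemma~\ref{l:zone} of the
zone, or of the zone minus its $\rho$-box if it has one.
\end{itemize}
Since $\partial\cA^+=L+\partial\cA^-$, the first two kinds cover exactly $L$ and the
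boxes. So we have a decomposition of $G$ into transversal copies. Copies from
different zones share fewer than $r$ vertices, and the remaining cases of
separation follow from (iii) and Lemma~\ref{l:simple}(b). No copy contains a member
of $\cB$, by (iv) and the definition of an intact zone. The multiplicity is
$h^{O(1)}\le K$.
\end{proof}

\section{Complete hypergraphs}\label{s:complete}

It remains to cover the edges that are not transversal. We do this by applying
Theorem~\ref{t:robust} in lower uniformities. The \emph{link} of a set $S$ in an
$r$-graph consists of the sets $e\setminus S$ for the edges $e\supseteq S$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Increase $k$ as far as the hypothesis on $n$ allows, and add isolated vertices to
$F$. We may then assume that $F$ has exactly $k$ vertices and that $\log n\le k$.
For $0\le i<r$, let $\cF_i$ be the family of non-empty links of $i$-sets $S$ in $F$,
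each taken on the vertex set $V(F)\setminus S$. Apply Theorem~\ref{t:robust} to each
$\cF_i$, with uniformity $r-i$ and $R=r$. (For this we add $i$ isolated vertices
to each member and discard them afterwards.) Let $K\ge k^{r+1}$ be a moderate upper
bound for the resulting values of $K$. Let $s$ be the least power of two exceeding
$K^{3r+2}$, and let $N_0$ be the product of the resulting values of $N^*$.

Put $m=\lceil\log_2K\rceil+1$ and $N=(N_0a)^m$, where the integer $a$ is as large as
possible subject to $sN\le n$. Each $N/N^*$ is $K$-rich. If $C$ is large, then
$a\ge ms$, and so $n-sN\le n/s$. Divide the vertices into $s$ parts of size $N$ and a
remainder $Y$.

The \emph{core} of a set consists of its vertices that lie in $Y$ or share a part
with another of its vertices. We process the sets $I$ of size at most $r$ that equal
their own cores, in order of decreasing size, ending with $I=\emptyset$. At step
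$I$ we cover all uncovered edges with core $I$. We use edge-disjoint copies of $F$,
each with vertex set $I\cup T$, where $T$ is transversal and avoids $Y$ and the
parts that meet $I$. These copies have core $I$. Their edges that do not contain $I$
have smaller cores, and we call them \emph{side edges}.

For a set $W$ with $|W|=j<r$, let $\ell(W)$ be the number of copies chosen so far
whose vertex set contains $W$ and whose core is not contained in $W$. Let
$\theta_j=K^{-3(r-j)}$, and call $W$ \emph{heavy} if $\ell(W)\ge\theta_jn^{r-j}$. We
maintain the bound
\begin{equation}\label{e:load}
\ell(W)\le2\theta_jn^{r-j}.
\end{equation}
An $(r-1)$-set $W$ lies in at most $k\ell(W)$ side edges. Also
$\sum_x\ell(W\cup\{x\})\le k\ell(W)$ when $|W|<r-1$. So by \eqref{e:load}, any set
extends by one vertex to a side edge or a heavy set in at most $2kK^{-3}n$ ways.

Consider step $I$, with $|I|=i$. Let $\cB$ consist of the transversal sets $T$ that
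avoid $Y$ and the parts meeting $I$, have size greater than $r-i$, and are such that
$I'\cup T$ is a side edge or is heavy for some $I'\subsetneq I$. This family is
$O(kK^{-3})$-sparse. If $i=r$ and $I$ is uncovered, choose greedily a transversal set
of $k-r$ vertices in the other parts that contains no member of $\cB$, and place a
copy of $F$ on it and $I$, with $I$ as an edge.

Now let $i<r$. The uncovered edges form an $F$-divisible $r$-graph, so the link of
$I$ in it is divisible with respect to $\cF_i$. All edges with a larger core have been
covered. Hence this link is obtained from $K_s^{r-i}(N)$ by deleting the parts that
meet $I$ and an $O(kK^{-3})$-sparse set coming from side edges. Decompose it by
Theorem~\ref{t:robust}, and extend each member of the decomposition by $I$ to a copy
of $F$. A side edge of one of these copies has more than $r-i$ vertices outside $I$.
So the new side edges are distinct, by separation, and were not covered earlier, by
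the choice of $\cB$.

It remains to check \eqref{e:load}. Only steps with $I\not\subseteq W$ contribute to
$\ell(W)$. If $|W\setminus I|>r-i$, then step $I$ contributes at most one, by
separation, and contributes nothing if $W$ is already heavy. Such steps contribute at
most $\theta_jn^{r-j}+1$ in total. If $|W\setminus I|\le r-i$, then the bound on the
multiplicity shows that step $I$ contributes at most $Kn^{r-i-|W\setminus I|}$. Given
$i$ and $I\cap W$, there are $O(n^{i-|I\cap W|}/s)$ choices for $I$, because a vertex
of $I\setminus W$ lies in $Y$ or shares a part with another vertex of $I$. These steps
contribute $O(Kn^{r-j}/s)\le\theta_jn^{r-j}/2$ in total. This proves \eqref{e:load}.

After the step $I=\emptyset$, every edge of $K_n^r$ has been covered exactly once.
\end{proof}

\end{document}
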